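\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}[2]{\mathrm{RM}^{#1}_{#2}}
\newcommand{\BW}{\mathrm{BW}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\length}[1]{\lVert{#1}\rVert}
\newcommand{\ip}[1]{\langle{#1}\rangle}
\newcommand{\rsd}{\ensuremath{\mathsf{rsd}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\title{Hardness of Maximum-Likelihood Decoding for\\ Reed-Muller Codes and Barnes-Wall Lattices}
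\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum-likelihood decoding is NP-hard when the code or lattice is part of the input. We study it for two classical families in which only the received word can be chosen: binary Reed-Muller codes and Barnes-Wall lattices. Running time is measured in the block length (or dimension) $N=2^n$. We have two main results.
\begin{enumerate}
\item The nearest codeword problem for Reed-Muller codes is NP-complete. The reduction is deterministic, and works for every degree between $\eps n$ and $(1-\eps)n$, hence at every constant rate. For each fixed degree $d\ge2$, the Exponential Time Hypothesis implies that exhaustive search is optimal up to a constant in the exponent.
\item The closest vector problem for Barnes-Wall lattices has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W}[1]$. Under this assumption, this answers a question of Micciancio and Nicolosi (ISIT '08) and of Grigorescu and Peikert (CCC '12) in the negative.
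\end{enumerate}
Both results rest on explicit received words that lie far beyond the minimum distance, but whose nearest points we can still describe exactly.
\end{abstract}

\section{Introduction}

In the \emph{nearest codeword problem} (NCP) for a code $\mathcal C\subseteq\F_2^N$, one is given a received word $r\in\F_2^N$ and an integer $t$, and must decide whether the Hamming distance $\Delta(r,\mathcal C)$ is at most $t$. In the \emph{closest vector problem} (CVP) for a lattice $\mathcal L\subset\C^N$, one is given $r\in\mathbb Q(i)^N$ and a rational $\eta$, and must decide whether some $w\in\mathcal L$ has relative squared distance (\rsd) $\frac1N\length{r-w}^2\le\eta$. These are the decision versions of maximum-likelihood decoding on the binary symmetric and Gaussian channels. Both are NP-complete when the code or lattice is part of the input~\cite{BMT,vEB}.

In applications the code or lattice is fixed in advance and has a great deal of structure, so these results need not apply. The Reed-Muller codes~\cite{Muller,Reed} and their Euclidean counterparts, the Barnes-Wall lattices~\cite{BW}, are natural test cases. They have simple recursive definitions, large symmetry groups, and fast unique decoders~\cite{Reed,MN}. The Barnes-Wall lattices, and the Reed-Muller codes of fixed degree, can even be list decoded in polynomial time almost up to their minimum distance~\cite{GP,GKZ}.

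Micciancio and Nicolosi~\cite{MN} asked whether CVP can be solved efficiently on Barnes-Wall lattices. Grigorescu and Peikert~\cite{GP} repeated the question, and pointed out that their lower bounds on the list size leave it open.

\paragraph{Hardness for specific families.}
There are fixed families of codes and lattices that are hard to decode~\cite{BN,Mic}, but they were built for that purpose. Guruswami and Vardy~\cite{GV} proved NP-hardness for Reed-Solomon codes, using the freedom to choose the field and the evaluation points. Fitting a low-degree multivariate polynomial is also NP-hard when the set of evaluation points is part of the input~\cite{GKS}. A Reed-Muller code offers no such freedom: it is determined by its length and degree, and every point of $\F_2^n$ counts equally. A Barnes-Wall lattice is determined by its dimension. To our knowledge, no hardness result excluded a $\poly(N)$-time maximum-likelihood decoder for either family.

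\subsection{Contributions}

Throughout, $N=2^n$, and the coordinates of a vector of length $N$ are indexed by $\F_2^n$. Let $\G=\Z[i]$ and $\phi=1+i$.

\begin{definition}
The Reed-Muller code $\RM dn\subseteq\F_2^N$ consists of the evaluation tables of the polynomials of degree at most $d$ in $n$ variables over $\F_2$. The Barnes-Wall lattices are given by $\BW_0=\G$ and
\[ \BW_n=\{[u,u+\phi v]:u,v\in\BW_{n-1}\}\subset\C^N. \]
\end{definition}

\paragraph{Reed-Muller codes.}
Our first theorem settles the complexity of NCP for all degrees bounded away from the two extremes.

\begin{theorem}\label{thm:rm}
Let $\eps>0$, and let $d(n)$ be an efficiently computable integer function with $\eps n\le d(n)\le(1-\eps)n$ for all large $n$. Then NCP for the codes $\RM{d(n)}n$ is NP-complete, under deterministic polynomial-time many-one reductions.
\end{theorem}

The input here is the whole $N$-bit received word, with no erasures or reliability information. Degrees $n/2+O(\sqrt n)$ give every limiting rate in $(0,1)$. The reduction can also take $n$ odd, so it covers the self-dual Reed-Muller codes. Since there is just one code of each length, preprocessing does not help: polynomial-size decoding circuits would imply $\mathrm{NP}\subseteq\mathrm{P}/\poly$.

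For fixed $d$, exhaustive search takes only quasi-polynomial time $2^{O(n^d)}$. For $d=1$ the fast Hadamard transform takes time $O(N\log N)$. We show that no comparable shortcut exists in higher degree, assuming the Exponential Time Hypothesis (ETH)~\cite{IPZ}.

\begin{theorem}\label{thm:fixed}
Assuming ETH, for every fixed $d\ge2$, NCP for $\RM dn$ cannot be solved in time $2^{o(n^d)}$. In particular, second-order Reed-Muller codes have no maximum-likelihood decoder running in time $N^{o(\log N)}$.
\end{theorem}

\paragraph{Barnes-Wall lattices.}
The minimum distance of $\BW_n$ is $\sqrt N$, which is \rsd{} $1$. The list decoder of~\cite{GP} solves CVP at \rsd{} $1-\eps$ in time $N^{O(\log(1/\eps))}$. We show that no fixed polynomial suffices for all constant distances.

\begin{theorem}\label{thm:bw}
CVP for the lattices $\BW_n$ is $\mathrm W[1]$-hard when parameterized by $\lceil\eta\rceil$, even if all numbers in the input have $O(\log N)$ bits. In particular, it has no $\poly(N)$-time algorithm unless $\mathrm{FPT}=\mathrm W[1]$. Assuming ETH, it cannot be solved in time $f(\lceil\eta\rceil)\cdot N^{o(\sqrt\eta)}$ for any computable $f$.
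\end{theorem}

The assumption $\mathrm{FPT}\ne\mathrm W[1]$ says that $k$-cliques in $M$-vertex graphs cannot be detected in time $f(k)\cdot\poly(M)$, and it follows from ETH. We do not prove that CVP for $\BW_n$ is NP-hard; see Section~\ref{sec:open}.

\subsection{Proof Overview and Techniques}

For both families, one can place a received word halfway along a minimum vector, which creates a tie between several nearest points. Adding $K$ such words creates $K$ choices. The overlaps between the minimum vectors make these choices interact, and the interactions can encode a hard problem. The difficulty is soundness. The distance to the intended solutions grows with $K$, so it far exceeds the minimum distance, and we must show that no unintended point is closer.

\paragraph{Reed-Muller codes.}
We use the code of degree $n-2s-1$, whose minimum-weight words are the flats of dimension $2s+1$. Let $Z$ be a union of $K$ coordinate subspaces of this dimension, with small intersections. The received word is close to the indicator of the points of $Z$ having weight at most $s$, which make up half of each subspace.

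The syndrome of a word defines a bilinear form on polynomials of degree $s$, and the rank of this form is a lower bound on the distance to the code. For our received word this bound is almost tight. A codeword that leaves $Z$ would force a large gap between the distance and the rank. So every nearest codeword is supported on $Z$, and is therefore a sum of some of the $K$ subspaces. By setting the received word suitably on their intersections, we make the distance count the edges of a cut in a given graph.

\paragraph{Barnes-Wall lattices.}
We take $K$ minimum vectors from $K$ orthogonal frames that have small mutual inner products. The main step shows that a short lattice vector splits into one \emph{lattice} vector for each frame, plus a nearly orthogonal remainder.

The proof uses integrality. After scaling, the inner product of a lattice vector with a random quadratic sign pattern is a Gaussian integer, so it cannot be close to normally distributed. A moment calculation then shows that a short lattice vector with small coordinates correlates with a signed translate of itself. Subtracting this translate and dividing by $\phi$ gives a shorter lattice vector. Iterating removes the spread-out part of a vector, and shows that its concentrated part was already close to the lattice.

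\subsection{Comparison of the Two Families}

Barnes-Wall lattices are built from a chain of Reed-Muller codes~\cite{Forney}, but Theorem~\ref{thm:rm} does not transfer through this construction. A received word placed at one level of the chain may be best approximated by lattice vectors that use the other levels. Moreover, our rank argument bounds the number of nonzero coordinates of an error, while a short Euclidean error can be nonzero everywhere. The two proofs are therefore independent. The one for codes tolerates $K=N^{\Omega(1)}$ choices, whereas the one for lattices needs $N$ to be very large in terms of $K$. This accounts for the difference between the two theorems.

\subsection{Other Related Work}

Seroussi and Lempel~\cite{SL} gave an efficient maximum-likelihood decoder for $\RM{n-3}n$. Amy and Mosca~\cite{AM} related decoding in degree $n-4$ to minimizing the number of $T$ gates in quantum circuits. In that range a syndrome has only $\poly(n)$ bits, so NP-hardness in terms of the syndrome length would not exclude time $\poly(N)$. Recent hardness results for Reed-Solomon and Gabidulin codes appear in~\cite{WZ,Gab}. Leone, Eisert and Oliviero~\cite{LEO} obtain an $\exp(\Omega(n^2))$ bound under ETH for problems about the stabilizer polytope, which is close in spirit to the case $d=2$ of Theorem~\ref{thm:fixed}.

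Several of our tools have earlier sources. Rank bounds on the distance to low-degree polynomials go back to Smolensky~\cite{Smo}. The syndrome form and its kernel underlie the error-locating decoders of~\cite{Pel,SSV}. Lemma~\ref{lem:weights} uses the Cauchy-Schwarz argument of Babai, Nisan and Szegedy~\cite{BNS}. The symmetries of $\BW_n$ form the Clifford group~\cite{NRS,KS}, and Kalra and Sinha~\cite{KaS} study lattice norms under Pauli measurements. The expansion of moments over self-dual codes comes from the invariant theory of this group~\cite{NRS,GNW}. The moment estimate~\eqref{eq:moments} is a variant of results of Bittel and Leone~\cite{BL}, and we include a direct proof. The norms of Barnes-Wall vectors below twice the minimum are studied in~\cite{Nebe,CHHY}.

\paragraph{Organization.}
Section~\ref{sec:comb} describes the points nearest to our received words, and Section~\ref{sec:red} gives the reductions. The proof of Theorem~\ref{thm:rm} needs only Fact~\ref{fact:rm}, Lemma~\ref{lem:pad}, and Sections~\ref{sec:confine} and~\ref{sec:np}. Section~\ref{sec:open} lists open problems.

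\section{Combinatorial Results}\label{sec:comb}

We identify a point of $\F_2^n$ with its support in $[n]$, and write $x_A=\prod_{j\in A}x_j$. The indicator vector of $S\subseteq\F_2^n$ is $\one_S$, and $e_x=\one_{\{x\}}$. Products of vectors are coordinate-wise, and logarithms are to base $2$.

We work with the scaled lattice $\Lambda_n=\phi^{-n}\BW_n$, so that \rsd{} becomes squared distance and the minimum distance is $1$. It is the $n$th tensor power of $\Lambda_1$, which has the $\G$-basis $\phi^{-1}(1,1)$, $(0,1)$; see~\cite{GP}. A \emph{unit} is one of $\pm1,\pm i$. Inner products are linear in the second argument.

\subsection{Helpful Lemmas}

\begin{fact}[{\cite[Chap.~13]{MS}}]\label{fact:rm}
The code $\RM dn$ has minimum distance $2^{n-d}$ and dual $\RM{n-d-1}n$. Consequently, the values of a codeword on any set of fewer than $2^{d+1}$ points can be prescribed arbitrarily. Its values on the points of weight at most $d$ can also be prescribed arbitrarily, and they determine it.
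\end{fact}

\begin{lemma}\label{lem:pad}
For every $r\in\F_2^N$ we have
\[ \Delta([r,r],\RM d{n+1})=2\Delta(r,\RM dn)\quad\text{and}\quad\Delta([r,0],\RM{d+1}{n+1})=\Delta(r,\RM dn). \]
\end{lemma}

\begin{proof}
For the upper bounds, use the codewords $[c,c]$ and $[c,0]$ with $c\in\RM dn$. For the lower bounds, note that each half of a word of $\RM d{n+1}$ lies in $\RM dn$, and so does the sum of the two halves of a word of $\RM{d+1}{n+1}$.
\end{proof}

For $a,b\in\F_2^n$, the \emph{Pauli operator} $P_{a,b}$ on $\C^N$ is given by $(P_{a,b}u)(x)=(-1)^{b\cdot x}u(x+a)$. These matrices are real and orthogonal, and they satisfy $P_{a,b}P_{a',b'}=\pm P_{a+a',b+b'}$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_b|\ip{f,P_{a,b}g}|^2=N\sum_x|f(x)|^2|g(x+a)|^2,\qquad\sum_P|\ip{f,Pg}|^2=N\length f^2\length g^2,
\end{equation}
where $P$ ranges over all $N^2$ Pauli operators. The next lemma is standard.

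\begin{lemma}\label{lem:sym}
The lattice $\Lambda=\Lambda_n$ has the following properties.
\begin{enumerate}
\item For every Pauli operator $P$ and unit $\zeta$, the operator $(1+\zeta P)/\phi$ maps $\Lambda$ into itself. So does multiplication by $\phi\one_A$, for every affine hyperplane $A$.
\item The following are unitary automorphisms of $\Lambda$: invertible linear changes of the index $x$; multiplication by $(-1)^{Q(x)}$ for $Q\in\RM2n$; and the Hadamard map $\phi^{-1}\bigl(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\bigr)$ applied to one tensor factor.
\item For all $u\in\Lambda$ and $Q\in\RM2n$ we have $\sum_x(-1)^{Q(x)}u(x)\in\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_j$ flip the $j$th bit of the index, and let $Z_j$ multiply by $(-1)^{x_j}$. A check on the basis of $\Lambda_1$ shows that $X_j$ and $Z_j$ preserve $\Lambda$ and act as the identity on $\Lambda/\phi\Lambda$. The same holds for multiplication by a unit, and hence for $-\zeta P$. This gives the first claim, since $\one_A=(1\pm P_{0,b})/2$ for some $b$, and $2=-i\phi^2$.

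For $j\ne k$, the substitution $x_k\mapsto x_k+x_j$ is the operator $1-(1-Z_j)(1-X_k)/2$. Multiplication by $(-1)^{x_jx_k}$ is $1-(1-Z_j)(1-Z_k)/2$, and the Hadamard map is $X_j(1+X_jZ_j)/\phi$. These are unitaries of finite order that map $\Lambda$ into itself, which gives the second claim. By the second claim it suffices to check the third for $Q=0$, where it holds on the tensor basis.
\end{proof}

The following list of $4N$ vectors is, up to symmetry, the one that attains the Johnson bound in~\cite{GP}.

\begin{lemma}\label{lem:one}
The vectors of $e_0+\phi\Lambda_n$ having squared norm less than $2$ are exactly the vectors $\zeta e_x$, for units $\zeta$ and $x\in\F_2^n$.
\end{lemma}

\begin{proof}
These vectors lie in the coset by Lemma~\ref{lem:sym}, since $e_0\in\Lambda_n$. Now let $w$ be any vector in the coset. Then $w\one_A\in\Lambda_n$ for every affine hyperplane $A$. If $w$ has two nonzero coordinates, a hyperplane separating them splits $w$ into two nonzero lattice vectors with disjoint supports, so $\length w^2\ge2$. Otherwise $w=\zeta e_x$, where $\zeta=\sum_yw(y)\in1+\phi\G$. If $|\zeta|^2<2$ then $\zeta$ is a unit.
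\end{proof}

\subsection{Confining the Nearest Codewords}\label{sec:confine}

\begin{lemma}\label{lem:confine}
Let $a\le s$ and $2s+1\le n$. Let $Z\subseteq\F_2^n$ be closed under taking subsets, and suppose that every minimal set not in $Z$ has size at most $a$. Let $r_0$ be the indicator of $\{x\in Z:|x|\le s\}$. Suppose that $r$ is supported on $Z$ and differs from $r_0$ in $b<2^{s-a}$ positions. Then every codeword of $\RM{n-2s-1}n$ that is nearest to $r$ is supported on $Z$.
\end{lemma}

\begin{proof}
For $y\in\F_2^N$, define a bilinear form on $\RM sn$ by
\[ M_y(f,g)=\sum_xy(x)f(x)g(x)\in\F_2. \]
Let $\rho=\wt(r_0)$. By Fact~\ref{fact:rm}, the words of $\RM sn$ take arbitrary values on the support of $r_0$, so $M_{r_0}$ has rank $\rho$. Changing one position of $y$ changes the rank by at most $1$. Hence $\rank M_r\ge\rho-b$.

Let $c$ be a nearest codeword, and let $E$ be the support of $r+c$. Comparison with the zero codeword gives $|E|\le\wt(r)\le\rho+b$. Since $c$ is orthogonal to $\RM{2s}n$, we have $M_r=M_{r+c}$. Thus $M_r$ is the standard dot product applied to restrictions to $E$. Let $V\subseteq\F_2^E$ be the restriction of $\RM sn$, and let $R=V\cap V^\perp$. Then $\dim V\le|E|-\dim R$, and so
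\[ \rho-b\le\rank M_r=\dim V-\dim R\le\rho+b-2\dim R. \]
It follows that $\dim R\le b$. Note that if $f\in\RM sn$ vanishes on $Z$, then $M_r(f,\cdot)=0$, so the restriction of $f$ to $E$ lies in $R$.

Suppose that $c(p)=1$ for some $p\notin Z$, and let $A\subseteq p$ be a minimal set not in $Z$. The monomial $x_A$ vanishes on $Z$. The product $x_Ac$ is nonzero and has degree at most $n-2s-1+a$, so its support has at least $2^{2s+1-a}$ points. These points lie outside $Z$, and hence in $E$. Fix $2^{s-a}$ of them. As $g$ ranges over $\RM{s-a}n$, the polynomials $x_Ag$ take arbitrary values on these points, by Fact~\ref{fact:rm}. They all lie in $\RM sn$ and vanish on $Z$. Therefore $\dim R\ge2^{s-a}>b$, a contradiction.
\end{proof}

\subsection{Lattice Points Beyond the Minimum Distance}

All constants in this subsection are computable from the stated parameters, and none depends on $n$. For $u\in\C^N$ define
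\[ \gamma(u)=\frac1N\sum_P|\ip{u,Pu}|^3. \]

\begin{lemma}\label{lem:moment}
For every $\eta\ge1$ there is $\tau\in(0,1]$ such that every nonzero $u\in\Lambda_n$ with $\length u^2\le\eta$ satisfies $\length u_\infty^2+\sqrt{\gamma(u)}\ge\tau$.
\end{lemma}

\begin{proof}
Replacing $u$ by $iu$ if necessary, we may assume that $g=\re u$ has $\sigma^2=\length g^2\in[\frac12,\eta]$. Let $Y=\sum_x(-1)^{Q(x)}g(x)$ for uniformly random $Q\in\RM2n$. By Lemma~\ref{lem:sym}, $Y$ is always an integer. We claim that for each $k\ge1$,
\begin{equation}\label{eq:moments}
\bigl|\E Y^{2k}-(2k-1)!!\,\sigma^{2k}\bigr|\le C(k,\eta)\cdot\bigl(\length u_\infty^2+\sqrt{\gamma(u)}\bigr).
\end{equation}
The lemma follows from this claim. Indeed, choose an even $m$ with $(2\pi^2\eta)^{m+1}/(m+1)!\le\frac14$. The Taylor polynomial $p(y)$ of $\cos(2\pi y)$ of degree $2m$ is at least $\cos(2\pi y)$ everywhere, so $\E p(Y)\ge1$. Substituting the moments $(2k-1)!!\,\sigma^{2k}$ would instead give
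\[ \sum_{k=0}^m\frac{(-2\pi^2\sigma^2)^k}{k!}\le e^{-\pi^2}+\frac14<\frac12. \]
So for some $k\le m$, the left side of~\eqref{eq:moments} is at least a positive constant.

\emph{Expanding the moments.} The moment $\E Y^{2k}$ is the sum of $\prod_jg(x_j)$ over the tuples $(x_1,\ldots,x_{2k})$ of points such that $\sum_jQ(x_j)=0$ for all $Q\in\RM2n$. View a tuple as an $n\times2k$ matrix. The condition says that its rows, together with the all-ones vector, span a self-orthogonal code.

For a self-orthogonal code $V\subseteq\F_2^{2k}$ of dimension $\ell$, let $S(V)$ be the sum of $\prod_jg(x_j)$ over all tuples whose rows lie in $V$. The complement of an information set of $V$ is an information set of $V^\perp\supseteq V$, so it contains a second information set of $V$. The points indexed by either of these two disjoint sets parameterize the tuples. Cauchy-Schwarz then shows that the terms of $S(V)$ have total absolute value at most $\sigma^{2\ell}\length g_\infty^{2k-2\ell}$. For $\ell<k$ this is at most $\eta^{k-1}\length u_\infty^2$. The number of codes depends only on $k$, so
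\[ \E Y^{2k}=\sum_{V=V^\perp}S(V)+O_{k,\eta}(\length u_\infty^2). \]
Each of the $(2k-1)!!$ codes generated by $k$ disjoint words of weight two contributes $\sigma^{2k}$. It remains to show that $|S(V)|\le\length u^{2k-3}\sqrt{\gamma(u)}$ for every other self-dual code $V$.

\emph{The remaining codes.} After reordering coordinates, $V=\{(y,Oy):y\in\F_2^k\}$, where $O^{\mathsf T}O=I$ and $O$ is not a permutation matrix. All rows and columns of $O$ have odd weight, so some column has weight at least $3$. This column is not all ones, because $O$ is injective and fixes the all-ones vector. Reordering again, we may assume that it is the first column $v'$, and that its first entry is $0$.

Let $v$ be $v'$ with its first entry changed to $1$. Then $v$ has even weight, and $Ty=y+(y\cdot v)v$ is an orthogonal involution that exchanges $v'$ with the first standard basis vector. Hence $TO$ is orthogonal and fixes that basis vector, so $TO=1\oplus O'$ for some $O'$.

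An invertible $k\times k$ binary matrix $B$ permutes $(\F_2^n)^k$, and so defines a permutation operator $U_B$ on $(\C^N)^{\otimes k}$. Writing $g=(u+\bar u)/2$, we see that $S(V)$ is an average of terms
\[ \ip{g_1\otimes G,\;U_O(f_1\otimes F)}, \]
where $f_1,g_1\in\{u,\bar u\}$, and $F,G$ are tensor products of $k-1$ vectors from $\{u,\bar u\}$. Let $P^{\otimes v}$ apply $P$ to each factor in the support of $v$. We have
\[ U_T=\frac1N\sum_{a,b}(-1)^{a\cdot b}P_{a,b}^{\otimes v}, \]
because on the basis vector indexed by $(x_1,\ldots,x_k)$, the sum over $b$ forces $a=\sum_jv_jx_j$. Since $U_O=U_T(1\otimes U_{O'})$ and $U_T$ is self-adjoint, each term has the form
\[ \Bigl\langle\frac1N\sum_Pc_P\,P^{\otimes v'}G,\;U_{O'}F\Bigr\rangle,\qquad\text{where }|c_P|=|\ip{Pg_1,f_1}|. \]
By~\eqref{eq:parseval}, $\sum_P|c_P|^2=N\length u^4$. The Pauli operators are real and $v'$ has weight at least $3$. So the $(P,P')$ entry of the Gram matrix of the vectors $P^{\otimes v'}G$ has absolute value at most $|\ip{u,PP'u}|^3\length u^{2k-8}$. The absolute row sums of this matrix, and hence its operator norm, are at most $N\gamma(u)\length u^{2k-8}$. The left vector in the last display therefore has norm at most $\length u^{k-2}\sqrt{\gamma(u)}$, and the right one has norm $\length u^{k-1}$. This proves~\eqref{eq:moments}.
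\end{proof}

For a subspace $H\subseteq\F_2^n$, say that $u$ is \emph{$\theta$-flat outside $H$} if $\length{u\one_{x+H}}\le\theta$ for every $x\notin H$. It is important that the constant in the next lemma does not depend on $H$.

\begin{lemma}\label{lem:split}
For all $\eta\ge1$ and $\eps>0$ there is $\theta>0$ with the following property. If $u\in\Lambda_n$ has $\length u^2\le\eta$ and is $\theta$-flat outside a subspace $H$, then $\dist(u\one_H,\Lambda_n)\le\eps$.
\end{lemma}

\begin{proof}
Let $\tau$ be the constant of Lemma~\ref{lem:moment} for $2\eta$, and put $\theta_0=\tau/(8\eta)$ and $\kappa=\tau^2/(64\eta^2)$. We describe one step of an iteration. The step assumes that $u\in\Lambda_n$ is $\theta$-flat outside $H$ for some $\theta\le\theta_0$, and that $f=u-u\one_H$ satisfies $0<\length f^2\le\eta$.

We first find a Pauli operator $P=P_{a,b}$ with $a\notin H$ and $|\ip{f,Pf}|\ge\kappa$. Pick $x_0$ with $f(x_0)\ne0$, and $b_0\in H^\perp$ with $b_0\cdot x_0=1$. Then
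\[ z=(1-P_{0,b_0})u/\phi=(1-P_{0,b_0})f/\phi \]
is a nonzero lattice vector with $|z(x)|^2\le2|f(x)|^2$ for all $x$. In particular $\length z^2\le2\eta$ and $\length z_\infty^2\le2\theta^2\le\tau/2$. Lemma~\ref{lem:moment} gives $\gamma(z)\ge\tau^2/4$. By~\eqref{eq:parseval}, the operators with $a\in H$ contribute at most
\[ \length z^2\sum_x|z(x)|^2\length{z\one_{x+H}}^2\le8\eta^2\theta^2\le\tau^2/8 \]
to $\gamma(z)$. The others contribute at most $4\eta^2\max_{a\notin H,b}|\ip{z,P_{a,b}z}|$, so this maximum is at least $2\kappa$. Each $\ip{z,P_{a,b}z}$ is a sum of four terms $\pm\frac12\ip{f,P_{a,b'}f}$ having the same $a$. This gives the desired $P$.

Choose a unit $\zeta$ with $\re(\zeta\ip{f,Pf})\le-\kappa/2$, and let
\[ u'=(1+\zeta P)u/\phi\in\Lambda_n,\qquad H'=H\cup(a+H). \]
The operator $(1+\zeta P)/\phi$ has norm at most $\sqrt2$, and acts separately on each coset of $H'$. So $u'$ is $2\theta$-flat outside $H'$, and $f'=u'-u'\one_{H'}$ satisfies
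\begin{equation}\label{eq:decrement}
\length{f'}^2\le\length{(1+\zeta P)f/\phi}^2=\length f^2+\re(\zeta\ip{f,Pf})\le\length f^2-\kappa/2.
\end{equation}
Let $A$ be a hyperplane that contains $H$ but not $a$. Then $\phi\one_A\cdot u'\one_{H'}=u\one_H+\zeta(Pu)\one_H$, and the last term has norm $\length{u\one_{a+H}}\le\theta$. Multiplication by $\phi\one_A$ maps $\Lambda_n$ into itself and has norm $\sqrt2$, so
\begin{equation}\label{eq:back}
\dist(u\one_H,\Lambda_n)\le\sqrt2\cdot\dist(u'\one_{H'},\Lambda_n)+\theta.
\end{equation}

Now let $T=\lceil2\eta/\kappa\rceil$ and $\theta=3^{-T}\min(\theta_0,\eps)$, and repeat the step while $f\ne0$. The flatness parameter stays below $\theta_0$ for $T$ steps, and by~\eqref{eq:decrement} we reach $f=0$ within that many. At that point $u\one_H=u$ is a lattice vector. Unwinding~\eqref{eq:back} bounds the original distance by $\sum_{j<T}(2\sqrt2)^j\theta\le\eps$.
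\end{proof}

A \emph{frame} is the image $(v_x)_{x\in\F_2^n}$ of the standard basis $(e_x)$ under a unitary automorphism of $\Lambda_n$. Lemmas~\ref{lem:one} and~\ref{lem:split} hold equally in the coordinates of any frame. We can now describe the lists that we need.

\begin{theorem}\label{thm:list}
For every $K\ge1$ there is $\mu=\mu(K)>0$ with the following property. Let $(v_{j,x})_x$ for $j\in[K]$ be frames with $|\ip{v_{j,x},v_{k,y}}|\le\mu$ whenever $j\ne k$. Then the vectors $w\in\sum_jv_{j,0}+\phi\Lambda_n$ with $\length w^2\le K+\frac12$ are exactly the vectors
\[ \sum_{j=1}^K\zeta_jv_{j,x_j},\qquad\text{for units }\zeta_j\text{ and }x_j\in\F_2^n. \]
\end{theorem}

\begin{proof}
Let $\eta=2K+1$ and $\eps=1/(100K^2)$, and take $\theta$ from Lemma~\ref{lem:split}. Put $h=2^{\lceil\eta/\theta^2\rceil}$ and $\mu=\eps/(Kh)$. The displayed vectors lie in the coset by Lemma~\ref{lem:one}, and their squared norms are at most $K+K^2\mu\le K+\frac12$.

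Conversely, let $w=\sum_jv_{j,0}+\phi u$ with $u\in\Lambda_n$ and $\length w^2\le K+\frac12$. The triangle inequality gives $\length u^2\le\eta$. For each $j$, write $u$ in the $j$th frame and start with $H_j=\{0\}$. While some other coset of $H_j$ carries squared norm more than $\theta^2$, add that coset to $H_j$. This can happen at most $\eta/\theta^2$ times. We obtain a subspace $H_j$ of size at most $h$, outside which $u$ is $\theta$-flat in this frame.

Let $\Pi_j$ be the orthogonal projection onto the span of $\{v_{j,x}:x\in H_j\}$. For $j\ne k$ we have $\length{\Pi_j\Pi_k}\le h\mu=\eps/K$. By Lemma~\ref{lem:split} there are $u_j\in\Lambda_n$ with $\length{\Pi_ju-u_j}\le\eps$. Define
\[ w_j=v_{j,0}+\phi u_j,\qquad p_j=\Pi_jw,\qquad w_0=w-\sum_{j=1}^Kw_j,\qquad p_0=w-\sum_{j=1}^Kp_j. \]
For $j\ge1$, the difference $p_j-w_j=\phi(\Pi_ju-u_j)+\sum_{k\ne j}\Pi_jv_{k,0}$ has norm at most $3\eps$. Hence $\length{p_0-w_0}\le3K\eps$. Expanding $\length{p_0}^2$ gives
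\[ \sum_{j=0}^K\length{p_j}^2=\length w^2+\sum_{\substack{j,k\ge1\\j\ne k}}\ip{p_j,p_k}\le(K+\tfrac12)(1+K\eps). \]
By the triangle inequality and the choice of $\eps$,
\[ \Bigl(\sum_{j=0}^K\length{w_j}^2\Bigr)^{1/2}\le\sqrt{(K+\tfrac12)(1+K\eps)}+6K\eps<\sqrt{K+1}. \]
By Lemma~\ref{lem:one}, $\length{w_j}^2\ge1$ for each $j\ge1$. So each of these squared norms is less than $2$, and the same lemma gives $w_j=\zeta_jv_{j,x_j}$. Finally, $w_0$ is a lattice vector of norm less than $1$, so it is zero.
\end{proof}

\section{Hardness Reductions}\label{sec:red}

\subsection{NP-Completeness for Reed-Muller Codes}\label{sec:np}

We reduce from Max-Cut on simple graphs, which is NP-complete~\cite{GJS}. The vertices will be represented by the following sets.

\begin{lemma}\label{lem:sets}
Let $K\ge3$, $s=64\lceil\log K\rceil$ and $n=32s+1$. In deterministic $\poly(K)$ time one can find sets $S_1,\ldots,S_K\subseteq[n]$ of size $2s+1$, all containing a common element, such that for all distinct $i,j,k$,
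\[ |S_i\cap S_j|\le s/4\qquad\text{and}\qquad S_i\cap S_j\not\subseteq S_k. \]
\end{lemma}

\begin{proof}
Split $[n]$ into the common element and $2s$ blocks of size $16$. Let each $S_i$ take one element from each block, independently and uniformly. Let $X_{ij}$ count the blocks on which $S_i$ and $S_j$ agree, and set
\[ \Phi=\sum_{i<j}2^{X_{ij}-s/4}+\#\{(i,j,k)\text{ distinct}:S_i\cap S_j\subseteq S_k\}. \]
Any outcome with $\Phi<1$ has the required properties, and
\[ \E\Phi\le K^2\bigl(\tfrac{17}{16}\bigr)^{2s}2^{-s/4}+K^3\bigl(1-\tfrac{15}{256}\bigr)^{2s}\le2K^3\cdot0.95^s<1. \]
After some of the choices are fixed, the expectation of each of the $O(K^3)$ terms is still a product over blocks, and can be computed exactly. So the method of conditional expectations finds such an outcome.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rm}]
The problem is in NP, with a codeword as the witness. For hardness, take a graph with vertex set $[K]$ and edge set $\mathcal E$, and apply Lemma~\ref{lem:sets}. We first work with the code $\mathcal C=\RM{n-2s-1}n$, whose length $2^n$ is polynomial in $K$. Let
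\[ F_i=\{x:x\subseteq S_i\}\qquad\text{and}\qquad Z=F_1\cup\cdots\cup F_K. \]

\emph{The set $Z$.} It is closed under taking subsets. Let $A$ be a minimal set not in $Z$, with distinct elements $p,p'$. Then $A\setminus\{p\}\subseteq S_i$ and $A\setminus\{p'\}\subseteq S_j$ for some $i,j$, and $i\ne j$ since $A\notin Z$. So every minimal set not in $Z$ has size at most $a=s/4+2$.

The codewords supported on $Z$ are exactly the sums $c_U=\sum_{i\in U}\one_{F_i}$ for $U\subseteq[K]$. Indeed, each $\one_{F_i}$ has degree $n-2s-1$. Conversely, let $c\in\mathcal C$ be supported on $Z$. The point $S_i$ lies only in $F_i$, so after adding some $c_U$ we may assume that $c$ vanishes at every $S_i$. If $c\ne0$, a point $A$ of maximum weight in its support has $|A|\le2s$ and $\sum_xc(x)x_A=1$. This is impossible, since $c$ is orthogonal to $\RM{2s}n$.

\emph{The received word.} For nonempty $J\subseteq[K]$, let $Z_J$ consist of the points that lie in $F_i$ exactly for $i\in J$. These cells partition $Z$. Each has even size, because flipping the common coordinate preserves it. Each $Z_{\{i,j\}}$ is nonempty, because it contains the point $S_i\cap S_j$. The cells with $|J|\ge2$ contain at most $h=K^22^{s/4}$ points in total.

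We construct $r$, supported on $Z$, such that
\begin{equation}\label{eq:bias}
\sum_{x\in Z_J}(-1)^{r(x)}=\begin{cases}-2&\text{if }J\in\mathcal E,\\0&\text{otherwise.}\end{cases}
\end{equation}
Start from the word $r_0$ of Lemma~\ref{lem:confine}. On the cells with $|J|\ge2$, we can achieve~\eqref{eq:bias} using at most $h$ changes. Since $F_i$ has dimension $2s+1$, the word $r_0$ equals $1$ on exactly half of it. So for $r_0$, the sum over $Z_{\{i\}}$ is an even number of absolute value at most $h$, and at most $h/2$ changes make it zero. The total number of changes is at most
\[ Kh=K^32^{s/4}<2^{3s/4-2}=2^{s-a}. \]

\emph{The distance.} By Lemma~\ref{lem:confine}, every nearest codeword is some $c_U$. On $Z_J$ the word $c_U$ is constant, with value $|J\cap U|\bmod2$. Therefore~\eqref{eq:bias} gives
\[ \wt(r+c_U)=\frac{|Z|}2-\frac12\sum_{x\in Z}(-1)^{r(x)+c_U(x)}=\frac{|Z|}2+\sum_{J\in\mathcal E}(-1)^{|J\cap U|}. \]
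Minimizing over $U$, we obtain
\[ \Delta(r,\mathcal C)=|Z|/2+|\mathcal E|-2\cdot\mathrm{maxcut}. \]

Finally, take a sufficiently large $n'\ge n/\eps$ with $n'=O(n)$. Both $d(n')$ and $n'-d(n')$ are at least $n$. Repeated use of Lemma~\ref{lem:pad} thus turns $r$ into a received word for $\RM{d(n')}{n'}$, and multiplies its distance by a known power of $2$. The length is still polynomial in $K$.
\end{proof}

\subsection{Reed-Muller Codes of Fixed Degree}

For fixed degree, extra variables can simulate arbitrary weights on the coordinates, including weight zero.

\begin{lemma}\label{lem:weights}
Fix $d\ge1$. Given $\omega:\F_2^m\to\Z$ with $|\omega(x)|\le2^m$, one can construct in time $2^{O(m)}$ a word $r$ on $n=O(m)$ variables, such that $\Delta(r,\RM dn)$ efficiently determines
\[ \mathrm{opt}(\omega)=\max_{p\in\RM dm}\sum_x\omega(x)(-1)^{p(x)}. \]
\end{lemma}

\begin{proof}
Let $L>m$, and let $\psi:\F_{2^L}\to\F_2^{m+1}$ be a linear surjection. For each $x$, choose $Y_x:\F_2^{m+1}\to\F_2$ such that $(-1)^{Y_x}$ has mean $2^{-m}\omega(x)$. For $z=(z_0,\ldots,z_d)\in\F_{2^L}^{d+1}$, put
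\[ r(x,z)=Y_x(\psi(z_0z_1\cdots z_d)). \]
This is a word on $n=m+(d+1)L$ binary variables. Let $\lambda$ be a nonzero $\F_2$-linear functional on $\F_{2^L}$, and let $p$ have degree at most $d$ in the bits of $z$. Applying Cauchy-Schwarz once for each $z_j$ differentiates $d+1$ times, which removes $p$. Hence
\[ \bigl|\E_z(-1)^{\lambda(z_0\cdots z_d)+p(z)}\bigr|^{2^{d+1}}\le\E_{h_0,\ldots,h_d}(-1)^{\lambda(h_0\cdots h_d)}\le d\,2^{-L}. \]
Expanding each $(-1)^{Y_x}$ in its Fourier series, we get for every $c\in\RM dn$ that
\[ \Bigl|2^m\sum_x\E_z(-1)^{r(x,z)+c(x,z)}-\E_z\sum_x\omega(x)(-1)^{c(x,z)}\Bigr|\le2^{3m+1}(d\,2^{-L})^{1/2^{d+1}}. \]
This is less than $\frac12$ for a suitable $L=O(m)$. Each $c(\cdot,z)$ lies in $\RM dm$, and $c$ may be independent of $z$, so the maximum of the second term over $c$ is the integer $\mathrm{opt}(\omega)$. The maximum of the first term is $2^{2m}(1-2\Delta(r,\RM dn)/N)$.
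\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
By the sparsification lemma~\cite{IPZ} and the standard linear-size reductions, ETH excludes time $2^{o(\nu)}$ for Max-Cut on $\nu$-vertex graphs of some constant maximum degree. Take such a graph, with edge set $\mathcal E$, and identify its vertices with elements of $[k]^d$ for $k=\lceil\nu^{1/d}\rceil$. By Lemma~\ref{lem:weights}, it suffices to encode its maximum cut as $\mathrm{opt}(\omega)$ using $m=O(k)$ variables.

Partition $\mathcal E$ into $O(1)$ matchings, and view each as an involution $\pi$ of $[k]^d$. As in a Bene\v s network~\cite{Benes}, every permutation of $[k]^d$ is a product of $2d-1$ permutations that each change only one coordinate. To see this, join the last $d-1$ coordinates of each $a$ to those of $\pi(a)$, and properly color the edges of this $k$-regular bipartite multigraph with $k$ colors. Change the first coordinate of $a$ to its color, recurse within all color classes in parallel, and then correct the first coordinate. Inserting identity maps, we can write $\pi=\pi_T\cdots\pi_1$, where $T=d(2d-1)$ and $\pi_t$ changes only coordinate $t\bmod d$.

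For each matching, take blocks $B_1,\ldots,B_T$ of $k$ variables each, indexed cyclically. The blocks $B_1,\ldots,B_d$ are shared by all the matchings, and the other blocks are private. For $a\in[k]^d$ and $0\le t\le T$, define a \emph{node} $A_t(a)$. It is a set of $d$ variables, one from each of $B_{t+1},\ldots,B_{t+d}$, where the variable in $B_j$ records coordinate $j\bmod d$ of $\pi_t\cdots\pi_1(a)$. Then $A_T(a)=A_0(\pi(a))$, and the nodes $A_0(a)$ are shared by all the matchings. There are no other coincidences among nodes.

The \emph{link} $A_{t-1}(a)\cup A_t(a)$ has $d+1$ elements. Any node inside it occupies $d$ consecutive blocks of the same cycle. Since $T\ge d+2$, the link contains no third node. We impose two conditions on $p\in\RM dm$:
\begin{enumerate}
\item $p$ vanishes at every point of weight at most $d$ that is not a node;
\item $p$ vanishes at every link with $t<T$.
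\end{enumerate}
The values of $p$ on the subsets of a $(d+1)$-set sum to zero. So under the first condition, the value at a link is the sum of the values at its two nodes. By Fact~\ref{fact:rm}, the polynomials satisfying both conditions correspond exactly to the maps $\chi:[k]^d\to\F_2$, via $\chi(a)=p(A_0(a))$. The value at the last link of $a$ is then $\chi(a)+\chi(\pi(a))$.

Give weight $2|\mathcal E|+1$ to each point where $p$ is required to vanish. For each edge $\{a,\pi(a)\}$, give weight $-1$ to the last link of one of its endpoints. Give weight $0$ to all other points. Every optimal $p$ satisfies both conditions, so $\mathrm{opt}(\omega)$ is a known constant plus twice the maximum cut. The weights are at most $2^m$ for large $\nu$.
\end{proof}

\subsection{Barnes-Wall Lattices}

An instance of \emph{Grid Tiling} assigns a nonempty set $S_j\subseteq[M]^2$ to each cell $j$ of a $k\times k$ grid. The goal is to choose labels $\lambda_j\in S_j$ so that every pair of adjacent cells is \emph{consistent}. This means that vertical neighbors agree in the first entry, and horizontal neighbors agree in the second.

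\begin{fact}[{\cite{Marx}; see~\cite[Chap.~14]{CFK}}]\label{fact:grid}
Grid Tiling is $\mathrm W[1]$-hard with parameter $k$. Assuming ETH, it cannot be solved in time $f(k)\cdot M^{o(k)}$ for any computable $f$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:bw}]
Take an instance of Grid Tiling, and let $K=k^2$. Let $q$ be the least power of $4$ such that $q\ge100K^2M^2$ and $q^{-3}\le\mu(K)$. Identify $[M]$ with a subset of $\F_q$, and $\F_2^n$ with the product of four planes $(\F_q^2)^4$. Then $N=q^8\le f(k)\cdot M^{16}$ for a computable $f$.

\emph{The frames.} Color the vertical pairs of adjacent cells with $1,2$ and the horizontal pairs with $3,4$, so that each color class is a matching. Choose slopes $m_{j,c}\in\F_q$ such that, for $j\ne j'$, we have $m_{j,c}=m_{j',c}$ exactly when $\{j,j'\}$ has color $c$. For a label $\lambda=(\alpha,\beta)$, put $(b_1,b_2,b_3,b_4)=(\alpha,\alpha,\beta,\beta)$ and define
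\[ A_{j,\lambda}=\prod_{c=1}^4\{(x,\,m_{j,c}x+b_c):x\in\F_q\},\qquad y_{j,\lambda}=q^{-2}\one_{A_{j,\lambda}}. \]
For fixed $j$, the sets $A_{j,\lambda}$ are distinct cosets of one subspace $U_j$ of dimension $n/2$.

Apply the Hadamard map to $n/2$ tensor factors, followed by a linear change of index that takes the corresponding coordinate subspace to $U_j$. Since $\phi^{n/2}=q^2$, this gives a frame $(v_{j,x})_x$ in which every vector has entries $\pm q^{-2}$ on a coset of $U_j$ and vanishes elsewhere. This frame includes every $y_{j,\lambda}$.

Lines of different slopes meet in one point, and two different cells share a slope in at most one plane. So vectors from different frames have inner product at most $q^{-3}$ in absolute value, and Theorem~\ref{thm:list} applies. More precisely, for $j\ne j'$,
\begin{equation}\label{eq:gram}
\ip{y_{j,\lambda},y_{j',\lambda'}}=\begin{cases}q^{-4}&\text{if the cells are not adjacent,}\\q^{-3}&\text{if they are adjacent and consistent,}\\0&\text{if they are adjacent and inconsistent.}\end{cases}
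\end{equation}

\emph{The received word.} Let $s_j=\pm1$ be a checkerboard coloring of the cells, and let $\rho=q^{-2}$. Put
\[ w^*=\sum_jv_{j,0},\qquad z=\sum_j\sum_{\lambda\in S_j}s_jy_{j,\lambda},\qquad r=\phi^{n-1}(\rho z-w^*). \]
The entries of $r$ have $O(\log N)$ bits, and can be computed in $\poly(N)$ time. For $u\in\Lambda_n$ and $w=w^*+\phi u$, the \rsd{} between $r$ and $\phi^nu\in\BW_n$ is
\[ \tfrac12\length{w-\rho z}^2=\tfrac12\bigl(\Psi(w)+\rho^2\length z^2\bigr),\qquad\text{where }\Psi(w)=\length w^2-2\rho\re\ip{w,z}. \]

\emph{The closest vectors.} Let $w$ minimize this distance. We have $\length{w^*}^2\le K+K^2q^{-3}$ and $\rho\length z\le KM^2q^{-2}$. Comparison with $w^*$ gives
\[ \length w\le\length{w^*}+2\rho\length z\le\sqrt{K+1/2}. \]
By Theorem~\ref{thm:list}, $w$ has the form $\sum_j\zeta_jv_{j,x_j}$. Call such a sum \emph{honest} if, for every $j$, its $j$th term is $s_jy_{j,\lambda_j}$ for some $\lambda_j\in S_j$.

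In $\re\ip{w,z}$, the pairs of vectors from the $j$th frame contribute $1$ if the $j$th term has this form, and at most $0$ otherwise. The pairs from different frames contribute at most $K^2M^2q^{-3}$ in absolute value. So a sum that is not honest has
\begin{equation}\label{eq:dishonest}
\Psi(w)\ge K-K^2q^{-3}-2\rho(K-1)-2K^2M^2q^{-5}\ge K-2\rho K+q^{-2}.
\end{equation}
Let $c_0=q^{-4}\sum s_js_{j'}$, summed over ordered pairs of distinct non-adjacent cells, so that $|c_0|\le q^{-3}/2$. By~\eqref{eq:gram}, an honest sum whose labels make $t$ adjacent pairs consistent has
\begin{equation}\label{eq:honest}
\bigl|\Psi(w)-(K-2\rho K+c_0-2tq^{-3})\bigr|\le2K^2M^2q^{-5}\le q^{-3}/2.
\end{equation}
Honest sums exist and lie in the coset. By~\eqref{eq:dishonest} and~\eqref{eq:honest}, the minimizer is one of them.

There are $2k(k-1)$ adjacent pairs. By~\eqref{eq:honest}, the Grid Tiling instance has a solution if and only if $r$ is within \rsd
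\[ \eta=\tfrac12\bigl(\rho^2\length z^2+K-2\rho K+c_0-4k(k-1)q^{-3}+q^{-3}\bigr) \]
of $\BW_n$. Since $\eta\le k^2$ and $N\le f(k)\cdot M^{16}$, the theorem follows from Fact~\ref{fact:grid}.
\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

The most immediate question is whether CVP for Barnes-Wall lattices is NP-hard. Grid Tiling is NP-hard when $k$ is part of the input, so our reduction would prove this if Theorem~\ref{thm:list} held with $\mu(K)=1/\poly(K)$. Our value of $\mu(K)$ is far smaller, mainly because each step in Lemma~\ref{lem:split} removes only a small amount of the norm.

Our reductions concern exact decoding. The relative gap between the two cases is only $1/\poly(N)$, and we do not know whether either problem is hard to approximate within a constant factor. The hard received words are also highly structured, so the results say nothing against efficient decoding of random noise near capacity.

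Finally, Theorem~\ref{thm:fixed} and Lemma~\ref{lem:pad} exclude, under ETH, a polynomial-time decoder for all degrees $2\le d\le(1-\eps)n$. Such decoders exist for $d\le1$ and for $d\ge n-3$~\cite{SL}. We leave open whether these are the only easy cases. The first one to consider is $d=n-4$.

\end{document}
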